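\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eb}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title[Attractors in the disk]{Boundary layers and the dimension of Navier--Stokes attractors in the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Without walls, the dimension of the attractor of the two-dimensional Navier--Stokes system is at most $G^{2/3}$ up to a logarithm, where $G$ is the Grashof number. We show that this law fails in the disk with the no-slip condition. For smooth time-periodic forces, with $G$ defined by the mean square of the force, the Hausdorff dimension can exceed $G^{7/8-\eta}$ for every $\eta>0$. The proof uses an oscillating boundary layer to expand volumes, and a general theorem that converts expansion of $n$-dimensional volumes into an $n$-dimensional unstable manifold.
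\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove a lower bound for the dimension of the attractor of the system
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla q=\Delta u+f,\qquad \operatorname{div}u=0,\qquad u|_{\partial\D}=0,
\end{equation}
in the unit disk $\D\subset\mathbb R^2$, with the viscosity normalized to $1$. The force is $T$-periodic in time, $\mathcal A$ is the global attractor of the period map, and the Grashof number is
\[
G=|\D|\Big(\frac1T\int_0^T\|f(t)\|^2dt\Big)^{1/2}.
\]

Upper bounds for $\dim\mathcal A$ come from interpolation inequalities. Pointwise inequalities, whose sharp forms Ilyin and Zelik \cite{IZ} found by means of Green's functions, lead to Lieb--Thirring inequalities \cite{EF}. These give Temam's estimate \cite{T} for no-slip walls:
\begin{equation}\label{Temam}
\dim\mathcal A\le cG .
\end{equation}
On the torus, a logarithmic pointwise inequality gives the much better estimate of Constantin, Foias and Temam \cite{CFT}:
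\begin{equation}\label{CFT}
\dim\mathcal A\le cG^{2/3}(1+\log G)^{1/3}.
\end{equation}
It also holds for the free boundary condition \cite{Zi}, and the exponent $2/3$ is optimal on the torus \cite{Liu}. Both proofs use the force only through its mean square, so they cover time-periodic forces; see \cite{CV}.

It has remained unclear whether a given no-slip wall changes the exponent or only obstructs the proof of \eqref{CFT}. In \cite{IKZ} the bound \eqref{Temam} is described as probably optimal. Kostianko, Ilyin, Stone and Zelik \cite{KISZ} proved the lower bound $cG^{2/3}$ in bounded domains. They also obtained matching two-sided bounds in terms of the $H^{-1}$-norm of the force. We know of no earlier lower bound with an exponent above $2/3$ in a fixed smooth domain.

\begin{theorem}\label{main}
For every $\eta>0$ and every sufficiently large $G$ there is a smooth time-periodic force in $\D$, with Grashof number at most $G$, such that
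\[
\dim_H\mathcal A\ge G^{7/8-\eta}.
\]
\end{theorem}

Thus \eqref{CFT} is false in the disk, and the optimal exponent for periodic forces lies in $[7/8,1]$. We do not determine it, and we do not treat steady forces. Our force is large during one short interval in each period, so the use of the mean square in $G$ matters.

In the first part of the paper we prove a general result, Theorem~\ref{share}. Suppose that the linearization along a periodic flow expands $n$-dimensional volumes. Then a force with almost the same Grashof number has a periodic solution with $n$ unstable multipliers. The idea of realizing the Lyapunov dimension as an actual dimension is due to Turaev and Zelik \cite{TZ}. The equalization of multipliers by a cyclic permutation is related to \cite{BB,EKZ}. To carry it out with forces alone, we use Lie brackets of controls, as in \cite{AS}.

In the second part we construct the flow. A force of size about $\lambda$ sustains a rotating vortex, which drives an oscillating layer of thickness $\lambda^{-1/2}$ at the wall. The layer amplifies about $\lambda^{1/2}$ wave packets, each at the rate $\lambda^{5/4}$. The rigidly rotating center of the vortex carries about $n$ packets, each decaying at the rate $n$. Gain and loss balance when
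\[
n^2\approx\lambda^{1/2}\lambda^{5/4},\qquad\text{that is,}\qquad n\approx\lambda^{7/8}.
\]
The amplification of a packet is only transient. We make it permanent by very small controls that act at a distance through the Green's function of the disk.

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product in $L^2$, and $Dv$ for the symmetric gradient. Also $\rot\psi=(\partial_2\psi,-\partial_1\psi)$, so that $\curl\rot=-\Delta$.

\section{Part I. General theory}

\subsection{Assumptions and preliminaries}
Let $H=\rot H^1_0(\D)$, let $P$ be the orthogonal projection onto $H$, and let $A$ be the Stokes operator. Put $B_wv=P(w\cdot\nabla v+v\cdot\nabla w)$. Integration by parts gives, for $z,v,w\in H$ of sufficient regularity,
\begin{equation}\label{Bform}
(z,B_wv)=-2\int w\cdot(Dz)v .
\end{equation}
A \emph{flow} is a smooth solenoidal field $u(t,x)$ vanishing on $\partial\D$. It solves \eqref{NS} with the force $f[u]=\partial_tu+Au+\frac12B_uu$. A \emph{control} is a flow with compact support in space and time. The linearization along $u$ is
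\begin{equation}\label{lin}
\partial_tv+Av+B_uv=0 .
\end{equation}
Its propagator over a time interval is compact and has norm at most $\exp\int\|\nabla u\|_\infty dt$. For a periodic flow, the propagator over one period is the \emph{monodromy}, and its eigenvalues are the \emph{multipliers}.

\subsection{Green's function and far fields}
Let $\cG(x,b)$ be the Dirichlet Green's function of $-\Delta$ in $\D$.

\begin{lemma}\label{far}
Let $w=\rot\varphi$ with $\varphi\in C_c^\infty(\D)$. Outside $\supp\varphi$ we have $B_wv=\rot g$ and $B_w^*z=\rot g^*$, where
\begin{align*}
g(x)&=2\int\varphi(b)\,Dv(b):\nabla_b^2\cG(x,b)\,db,\\
g^*(x)&=-\int\varphi(b)\big[2Dz(b):\nabla_b^2\cG(x,b)+\nabla\curl z(b)\cdot\rot_b\cG(x,b)\big]db .
\end{align*}
Moreover, for every traceless symmetric matrix $\beta$,
\begin{equation}\label{Glow}
\big|\nabla_x\big(\beta:\nabla_b^2\cG(x,b)\big)\big|\ge c(1-|x|)|\beta| .
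\end{equation}
\end{lemma}

\begin{proof}
The stream function of $y\in H$ at $x$ is $(y,\rot\cG(x,\cdot))$. Insert this in \eqref{Bform} and integrate by parts, using that $\cG(x,\cdot)$ is harmonic near $\supp\varphi$. This gives both formulas.

In complex notation $2\pi\cG=\log|1-\bar xb|-\log|x-b|$. Hence, up to a constant factor, $\beta:\nabla_b^2\cG$ is the real part of a holomorphic function of $x$ with derivative
\[
\beta(b-x)^{-3}-\bar\beta x(1-x\bar b)^{-3}.
\]
Here $\beta$ is identified with a complex number. Since $|x-b|\le|1-x\bar b|\le2$, we obtain \eqref{Glow}.
\end{proof}

\subsection{Control of the linearized Euler equation}
For a control $w$ let $U(w)$ be the propagator of $\partial_tv+B_wv=0$ in $H$. These operators form a group.

Let $\mathfrak g$ be the set of compact operators $X$ with the following property. On every bounded interval of $s$, the family $e^{sX}$ is a uniform limit, in operator norm, of families $U(w_s)$ with $w_s$ continuous in $s$. By the product formulas for sums and commutators, $\mathfrak g$ is a norm-closed Lie algebra.

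\begin{proposition}\label{Lie}
There is an open dense set $\mathcal O\subset\D\times\D$, disjoint from the diagonal, such that the operator
\[
v\mapsto(v,\Delta\rot\varphi)\,\Delta\rot\varphi'
\]
belongs to $\mathfrak g$ whenever $\varphi,\varphi'\in C_c^\infty(\D)$ and $\supp\varphi\times\supp\varphi'\subset\mathcal O$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $w_1,w_2$ be steady fields with disjoint compact supports. Put $B_i=B_{w_i}$ and $U_i(t)=e^{tB_i}$. By Lemma~\ref{far}, the operators $B_1B_2$ and $B_2B_1$ are smoothing, so $X=[B_1,B_2]$ is compact. We have
\[
[U_1(t),U_2(t)]=\int_0^t\!\!\int_0^tU_2(s')U_1(s)XU_1(t-s)U_2(t-s')\,ds\,ds' .
\]
Therefore $U_1(t)U_2(t)U_1(-t)U_2(-t)=I+t^2X+o(t^2)$ in norm, and $X\in\mathfrak g$.

\emph{Step 2.} Let $\varphi,\varphi',\chi\in C_c^\infty(\D)$ have disjoint supports, and put $B=B_{\rot\varphi}$, $B'=B_{\rot\varphi'}$. Let $e$ be a unit vector and $e^\flat=\rot(e\cdot x)$. Take
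\[
w_1=k^{-3/2}\rot(\chi\cos(k\,e\cdot x)),\qquad w_2=k^{-3/2}\rot(\chi\sin(k\,e\cdot x)),\qquad k\to\infty .
\]
If $v$ is smooth near $\supp\chi$, then $B_iv=v\cdot\nabla w_i+O(k^{-1/2})$ in $L^2$. So for $z,v$ smooth near $\supp\chi$, formula \eqref{Bform} gives
\[
(z,B_2B_1v)\to\mathcal K(z,v):=\int\chi^2\,(e\cdot v)\;e^\flat\cdot(Dz)e^\flat,\qquad (z,B_1B_2v)\to-\mathcal K(z,v).
\]
This is the kinetic alpha effect of \cite{FSS}.

Consider $X_k=[[B',B_2],[B_1,B]]\in\mathfrak g$. We have $\|B_iB\|=O(k^{1/2})$ and $\|BB_i\|=O(k^{-1/2})$. Also $k^{1/2}BB_i\to0$ strongly, by the Riemann--Lebesgue lemma. The same holds with $B'$ in place of $B$. Finally, $B'B_iB$ and $BB_iB'$ are $O(k^{-\infty})$ as maps into functions smooth near $\supp\chi$. Of the eight terms of $X_k$, only $B'B_2B_1B$ and $-BB_1B_2B'$ therefore survive. The $X_k$ are bounded, and
\begin{equation}\label{Xk}
(z,X_kv)\to\mathcal K(B'^*z,Bv)+\mathcal K(B^*z,B'v).
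\end{equation}

\emph{Step 3.} The dual of the space of compact operators is the trace class. Let a functional $X\mapsto\sum_i(z_i,Xv_i)$, with $\sum\|z_i\|\|v_i\|<\infty$, vanish on $\mathfrak g$. Apply it to \eqref{Xk}, concentrate $\chi^2$ at a point $a$, and use Lemma~\ref{far}. Denote by $b$ and $b'$ the variables of $\varphi$ and $\varphi'$. Where $a,b,b'$ are distinct, we obtain an identity of distributions in $(b,b')$:
\begin{equation}\label{ident}
\sum_jF_j(a,e;b,b')\,T_j(b,b')=0 .
\end{equation}
The sum is finite. The $T_j$ are derivatives of the kernel $\sum z_i\otimes v_i$, and the $F_j$ are explicit smooth functions that do not depend on the functional.

Four of the $T_j$ are the components of $\sum Dz_i(b')\otimes Dv_i(b)$. We call these terms principal. Up to a constant, their coefficients are
\[
\partial_e\partial_{e^\flat}\big(\beta':\nabla_{b'}^2\cG(a,b')\big)\;\partial_{e^\flat}\big(\beta:\nabla_b^2\cG(a,b)\big).
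\]
Here $\partial_e$ and $\partial_{e^\flat}$ act on $a$, and $\beta,\beta'$ run through a basis of traceless symmetric matrices. As $a\to b'$, these coefficients have order $|a-b'|^{-4}$, while all the other $F_j$ are $O(|a-b'|^{-3})$.

Fix $(b,b')$ and consider a linear relation among the $F_j$, viewed as functions of $(a,e)$. The leading singularities of the first factor, for the two choices of $\beta'$, are linearly independent. Varying $e$ and using \eqref{Glow}, we see that the relation contains no principal term. So each principal coordinate vector is a linear combination of the vectors $(F_j(a,e;b,b'))_j$.

Let $\mathcal O$ be the set of pairs $b\ne b'$ near which the span of these vectors has constant dimension. It is open and dense, since the dimension is lower semicontinuous and bounded. On $\mathcal O$ the combinations can locally be chosen smooth in $(b,b')$. Hence \eqref{ident} implies $\sum Dz_i(b')\otimes Dv_i(b)=0$ on $\mathcal O$.

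Since $(v,\Delta\rot\varphi)=-2(Dv,D\rot\varphi)$, the functional vanishes on the operator in the statement. The Hahn--Banach theorem completes the proof.
\end{proof}

\subsection{From volumes to unstable manifolds}

\begin{theorem}\label{share}
Let $u$ be a $T_0$-periodic flow. Suppose that the product of the $n$ largest moduli of its multipliers exceeds $1$. Then for every $\eta>0$ there is a smooth time-periodic force whose Grashof number exceeds that of $f[u]$ by at most $\eta$, and for which $\dim_H\mathcal A\ge n$.
\end{theorem}

\begin{proof}
Let $M$ be the monodromy. Let $E$ be the real spectral subspace of all multipliers that are at least as large in modulus as the $n$th. Let $\Pi$ be the spectral projection onto $E$, put $E^*=\Pi^*H$, and let $d=\dim E\ge n$.

The fields in $E$ and $E^*$ lie in $H^1_0$ and are smooth in $\D$. For such a field, $\Delta\curl v=0$ implies $v=0$. We can therefore choose points $b_1,\dots,b_d$ such that the functionals $\Delta\curl v(b_j)$ form a basis of the dual of $E$. Choose $b_1',\dots,b_d'$ in the same way for $E^*$. After a small perturbation, all $(b_j,b_i')$ lie in $\mathcal O$.

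Take narrow bumps $\varphi_j$, $\varphi_i'$ at these points, and let $R_{ij}\in\mathfrak g$ be the operators from Proposition~\ref{Lie}. All products $R_{ij}R_{i'j'}$ vanish, so
\[
\prod e^{s_{ij}R_{ij}}=I+\sum s_{ij}R_{ij}.
\]
The map $s\mapsto\Pi(I+\sum s_{ij}R_{ij})M|_E$ is an affine bijection onto $\operatorname{End}E$. Thus there is a continuous family of controls $w_\Xi$ on $(-1,0)$, indexed by $\Xi\in\operatorname{End}E$ with $\|\Xi\|\le2$, such that
\[
\|\Pi U(w_\Xi)M|_E-\Xi\|\le1/4 .
\]

Let $C(\Xi)$ be the propagator of \eqref{lin} over $[0,T_0]$ along $u+h^{-1}w_\Xi((t-T_0)/h)$. As $h\to0$, it converges weakly to $U(w_\Xi)M$, uniformly in $\Xi$. Indeed, after rescaling time the solutions are bounded in $H$, and their weak limits solve the inviscid equation against compactly supported test fields. Since $w_\Xi$ has compact support, they solve it against all smooth fields in $H$. Fix $h$ so small that the blocks $C_{ij}$ of $C(\Xi)$, relative to $H=E\oplus\ker\Pi$, satisfy $\|C_{11}(\Xi)-\Xi\|\le1/2$.

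Now precede this modified period by $J$ unmodified ones. We obtain a periodic flow with monodromy $C(\Xi)M^J$. Write $M^J=X\oplus Y$. As $J\to\infty$, we have $\|Y\|\|X^{-1}\|\to0$. The singular values $\sigma_1\ge\sigma_2\ge\dots$ of $X$ satisfy $\sigma_1\cdots\sigma_n\to\infty$ by Weyl's inequality.

Let $X=O_1\Sigma O_2^T$ be the singular value decomposition. Put $Q=O_2\mathsf PO_1^T$, where $\mathsf P$ permutes the first $n$ basis vectors cyclically and fixes the others. Then $Q$ is orthogonal, and $QX$ has $n$ eigenvalues of modulus $(\sigma_1\cdots\sigma_n)^{1/n}>1$.

The graph of $\Gamma:E\to\ker\Pi$ is invariant under $C(\Xi)M^J$, with induced map $QX$, provided that
\[
\Gamma=(C_{21}+C_{22}Y\Gamma X^{-1})Q^{-1},\qquad C_{11}+C_{12}Y\Gamma X^{-1}=Q .
\]
For large $J$ the first equation defines a contraction. Its solution $\Gamma(\Xi)$ is continuous in $\Xi$ and bounded uniformly in $J$. The left side of the second equation is then within distance $1$ of $\Xi$. By Brouwer's theorem it equals $Q$ for some $\|\Xi\|\le2$.

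The resulting periodic solution of \eqref{NS} has at least $n$ multipliers outside the unit circle. Its unstable manifold has dimension at least $n$ and lies in the attractor. The force in the modified period is bounded independently of $J$, so the Grashof number tends to that of $f[u]$ as $J\to\infty$.
\end{proof}

\section{Part II. Application to a rotating vortex}

Fix a large even integer $m$. For $\lambda\to\infty$ put
\[
\eb=\lambda^{-1/4},\qquad\delta=\lambda^{-1/2},\qquad\rho=\eb^{1/(m+3)},\qquad r_1=\rho^6 .
\]
The constants $c,C$ may depend on $m$ and on the parameters $K,N$ introduced below, but not on $\lambda$. The letter $p$ denotes \emph{absolute} exponents, which may change from line to line. In particular, $\rho^{-p}$ is an arbitrarily small power of $\lambda$ when $m$ is large.

\subsection{The rotating wave}

\begin{proposition}\label{wave}
There is a flow $u$, stationary in a frame rotating with angular velocity $\lambda\Omega$, where $\Omega\asymp1$, with the following properties.

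\textup{(a)} $\|f[u]\|\le C\rho^{-p}\lambda$, $\|u\|_\infty\le C\lambda$, $\|\nabla u\|_\infty\le C\lambda^{5/4}$, and $\|u\|_{C^2}\le\lambda^p$.

\textup{(b)} The flow is a rigid rotation in $|x|\le r_1$.

\textup{(c)} There are $\ell_f\asymp\delta$ and $s_1\asymp\eb$ such that, with $\phi=\theta-\lambda\Omega t$ and $y=(1-r)/\ell_f\le1/\rho$,
\[
u=\lambda s_1\big(U_\phi(y)e_\theta+O(\eb^{3/4})\big),\qquad U_\phi(y)=\cos m\phi-e^{-y}\cos(m\phi+y).
\]
The polar components of $u$ are trigonometric polynomials in $\phi$ of degree at most $C$.
\end{proposition}

\begin{proof}
Divide velocities by $\lambda$ and pass to the rotating frame. The viscosity becomes $\delta^2$. We must solve the steady vorticity equation up to an error $C\rho^{-p}\eb^4$ in $H^{-1}$.

\emph{Step 1: the vortex.} We construct an approximate Kelvin wave (compare \cite{Bu}) in the disk of radius $1/\rho$. Let $\omega_0(r)$ be smooth, equal to $2$ for $r\le1$, zero for $r\ge1+d$, and strictly decreasing in between. Let $\Omega_0(r)$ be the corresponding angular velocity. Let $\mathcal K_j$ be the Dirichlet inverse of $-\Delta$ on the harmonic $\cos jm\theta$. Its kernel is positive, decreases strictly in $j$, and converges as $\rho\to0$. Consider the operators
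\[
T_j(\Omega)=\frac{|\omega_0'|}{r(\Omega_0-\Omega)}\,\mathcal K_j\qquad\text{on }C[1,1+d].
\]
As $d,\rho\to0$, the spectral radius of $T_1(\Omega)$ tends to $1/(m(1-\Omega))$. So for small fixed $d$ it equals $1$ at some $\Omega^{(0)}$ close to $1-1/m$, with $\Omega^{(0)}<\Omega_0$ on $[1,1+d]$.

By the Krein--Rutman theorem, the eigenvalue $1$ of $T_1$ is simple, with positive eigenfunction and positive adjoint eigenfunction. Also, $I-T_j$ is invertible for $j\ge2$. All of this is uniform in $\rho$.

Seek a wave with vorticity $\omega_0+\sum a^i\omega_i$ and angular velocity $\sum a^i\Omega^{(i)}$. Here $\omega_1$ is the eigenfunction times $\cos m\theta$. With $-\Delta\psi_i=\omega_i$, the Euler equation at order $a^i$ reads
\[
(\Omega_0-\Omega^{(0)})\partial_\theta\omega_i+r^{-1}\omega_0'\,\partial_\theta\psi_i=\Omega^{(i-1)}\partial_\theta\omega_1+\dots .
\]
The dots stand for a known sine polynomial in $m\theta$ of degree at most $i$, supported in $1\le r\le1+d$. The number $\Omega^{(i-1)}$ is fixed by solvability in the first harmonic. Then $\omega_i$ is a smooth cosine polynomial of degree at most $i$, with zero mean and the same support. Take $a=\rho$ and stop when the remainder is $O(\eb^4)$.

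Shrink space by the factor $\rho$, keeping the values of the vorticity. Add to the flow and to the frame a rigid rotation that makes the mean velocity on $\partial\D$ zero. The viscous error is $\delta^2\|\nabla\omega\|=O(\eb^4)$. The vorticity is constant outside the vortex. On the wall, the $j$th harmonic of the tangential velocity is $O(\rho^{2+j(m+1)})$, and the first has exactly this order. After a rotation, the tangential velocity is therefore
\[
S=s_1\cos m\theta+s_2\cos2m\theta+O(\rho^{-p}\eb^3),\qquad s_1\asymp\eb,\quad s_2=O(\rho^{-p}\eb^2).
\]

\emph{Step 2: the layer.} Put $Y=(1-r)/\delta$. Add to the stream function a term $\delta\chi(\theta,Y)$, where $\chi=O(\eb)$ decays exponentially in $Y$. Add also the harmonic function with boundary values $-\delta\chi(\theta,0)$. Near the wall, the vorticity equation multiplied by $-\delta$ becomes
\[
(-\Omega\partial_\theta-\partial_Y^2)\chi_{YY}=-(S+\chi_Y)\chi_{YY\theta}+\big(YS'+\chi_\theta-\chi_\theta|_{Y=0}\big)\chi_{YYY}+O(\eb^3e^{-cY}).
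\]
We take $\chi=\chi_1+\chi_2+\chi_3$. The first term is the Stokes layer
\[
\partial_Y\chi_1=-s_1e^{-y}\cos(m\theta+y),\qquad y=Y\sqrt{m\Omega/2}.
\]
The term $\chi_2=O(\rho^{-p}\eb^2)$ cancels the quadratic terms formed from $\chi_1$ and $s_1\cos m\theta$. It contains only the harmonics $0$ and $2m$, and is found from ordinary differential equations with constant coefficients. In the harmonic $2m$, a decaying homogeneous solution lets us impose $\partial_Y\chi_2=-s_2\cos2m\theta$ at $Y=0$. The harmonic $0$ leaves a constant slip $O(\eb^2)$. We remove it by another rigid rotation of the outer flow and of the frame.

The remaining slip, including that of the harmonic function, is $O(\rho^{-p}\eb^3)$. We remove it by any exponentially decaying $\chi_3$ of this size with $\chi_3(\theta,0)=0$. Finally we cut $\chi$ off away from the wall.

The error in the vorticity equation near the wall is $O(\rho^{-p}\eb^3\delta^{-1}e^{-cY})$. By Hardy's inequality its $H^{-1}$-norm is $O(\rho^{-p}\eb^3\delta^{1/2})=O(\rho^{-p}\eb^4)$. The nonconstant part of the harmonic function is $O(\eb^3r^m)$. So it is $O(\rho^{-p}\eb^4)$ on the vortex, with its first derivatives, and the error it causes there is admissible.

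\emph{Step 3: the center.} For $r<\rho/2$ the stream function is that of a rigid rotation plus a harmonic function of size $O((r/\rho)^m)$. Cut off the latter between $r_1$ and $2r_1$. There its derivatives of order at most four are $O(\rho^{5m-24})=O(\eb^4)$. Properties (a)--(c) now follow from the construction.
\end{proof}

\subsection{Instability of the layer}
For $m\phi=\pi/2$ the profile is $U(y)=e^{-y}\sin y$. The following long-wave argument is in the spirit of \cite{DH}.

\begin{lemma}\label{Ray}
For this $U$ there are $\alpha>0$ and $\mathsf c$ with $\operatorname{Im}\mathsf c<0$ such that
\begin{equation}\label{Rayleigh}
((U-\mathsf c)^2Z')'=\alpha^2(U-\mathsf c)^2Z
\end{equation}
has a nonzero solution $Z\in H^1_0(0,\infty)$. The eigenvalue $\mathsf c$ is isolated.
\end{lemma}

\begin{proof}
The function $U$ has a unique global maximum $U_*>0$. It is attained at $\pi/4$ and is nondegenerate. Put $\mathsf c=U_*+\alpha^{2/3}\xi$, with $\xi$ in a compact subset of $\mathbb C\setminus(-\infty,0]$, and let $\alpha\to0$.

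Take the decaying solution with $Z(\pi/2)=1$, and let $q=(U-\mathsf c)^2Z'$. The ratio $\varrho=q/(\alpha Z)$ satisfies
\[
\varrho'=\alpha\big[(U-\mathsf c)^2-\varrho^2(U-\mathsf c)^{-2}\big],\qquad\varrho(\infty)=-\mathsf c^2 .
\]
On $[\pi/2,\infty)$ we have $|U-\mathsf c|\ge c$ and $U=O(e^{-y})$. Hence $q(\pi/2)=-\alpha\mathsf c^2+O(\alpha^2)$.

Since $\int_0^{\pi/2}|U-\mathsf c|^{-2}=O(1/\alpha)$, on $[0,\pi/2]$ the function $Z$ is bounded and $q$ varies by $O(\alpha^2)$. Thus
\[
Z(0)=1+\alpha\mathsf c^2\int_0^{\pi/2}\frac{dy}{(U-\mathsf c)^2}+O(\alpha)\longrightarrow1+C\xi^{-3/2},\qquad C>0 .
\]
The limit vanishes at $\xi=C^{2/3}e^{-2\pi i/3}$. Apply Hurwitz's theorem.
\end{proof}

\subsection{Packets}
Fix large numbers $K$ and $N$. The first will be an absolute constant, and the second will be chosen last. A \emph{packet} of scale $\ell$ is a field $z(t)\in H\cap H^1_0$ with the following properties.

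\smallskip
(P1) It is supported in a \emph{cell}: a possibly moving disk of radius $\ell/\rho$, intersected with $\overline\D$. We have $\|z\|\le C$ and $\|z\|_{H^1}+\|\partial_tz\|_{H^1}\le\lambda^p$.

(P2) For every control $w$ and every solution $v$ of \eqref{lin} along $u+w$,
\[
\Big|\frac d{dt}(z,v)+(z,B_wv)\Big|\le\lambda^{-N}\|v\|_{H^1}.
\]

\smallskip
We call the packet \emph{writable} at a given time if the following holds. For every unit vector $e$ there is a smooth solenoidal field $w_1$, compactly supported in $\D$ within distance $C\ell$ of the center of the cell, such that
\[
|\nabla^jw_1|\le C_j\ell^{-j},\qquad(z,\partial_ew_1)\ge1 .
\]

Suppose that the rescaled packets converge weakly to profiles from a compact set of nonzero fields in $L^2$. Then they are writable, because the curl of such a field is not invariant under translations in any direction.

By \eqref{Bform}, property (P2) follows if, for all $v\in H\cap H^1_0$,
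\begin{equation}\label{adj}
\big|(\partial_tz+2(Dz)u,v)-(\nabla z,\nabla v)\big|\le\lambda^{-N}\|v\|_{H^1}.
\end{equation}

\begin{lemma}\label{packets}
Take any initial time as $t=0$.

\textup{(a)} Let $\ell_s=\lambda^{-7/16}$. There are two families of \emph{slow} packets of scale $\ell_s$, defined and writable for $0\le t\le\ell_s^2$. They lie in two disks of radius $r_1/20$, whose centers are antipodal, have modulus $r_1/8$, and move with the fluid. Each family consists of at least $c\rho^{14}\lambda^{7/8}$ packets with disjoint cells.

\textup{(b)} There are two families of \emph{fast} packets of scale $\ell_f$, defined for $0\le t\le\tau:=CK\lambda^{-5/4}\log\lambda$. They are evenly spaced along two antipodal arcs of $\partial\D$ of length $c\le1/10$. Each family consists of at least $c\rho\lambda^{1/2}$ packets with disjoint cells. They are writable for $t\le\lambda^{-2}$, and $\|z(\tau)\|\le\lambda^{-K}$.
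\end{lemma}

\begin{proof}
(a) Where $u$ is rigid, the left side of \eqref{adj} vanishes for $z=\rot\zeta$ if $\partial_t\zeta+u\cdot\nabla\zeta+\Delta\zeta=0$. Take for $\zeta$ the heat kernel at time $2\ell_s^2-t$, multiplied by $\ell_s^2$ and carried by the rotation. Cut it off at distance $\ell_s/\rho$. The error is $O(\lambda^{-\infty})$.

(b) We construct approximate solutions to high order, as in \cite{Gr}. Let $m\theta_0$ be close to $\pi/2$ modulo $2\pi$. Use the variables
\[
X=(\theta-\theta_0)/\ell_f,\qquad y,\qquad s=\lambda s_1t/\ell_f,
\]
and put $\nu=(\lambda s_1\ell_f)^{-1}\asymp\eb$ and $U=U_{\theta_0}$. For $z=\rot\zeta$ and $v=\rot\psi$, the form in \eqref{adj} equals $\lambda s_1\ell_f^{-1}(\mathfrak a_0+\mathfrak a_1)$, where
\[
\mathfrak a_0(\zeta,\psi)=\int\big(\nabla\zeta_s\cdot\nabla\psi+U\nabla\zeta_X\cdot\nabla\psi+U'\zeta_y\psi_X-\nu\Delta\zeta\,\Delta\psi\big)\,dX\,dy .
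\]
On functions $e^{i\alpha X-\mu s}Z(y)$ this form becomes
\[
\int_0^\infty\Big[(i\alpha U-\mu)(Z'\bar\Psi'+\alpha^2Z\bar\Psi)-i\alpha U'Z'\bar\Psi-\nu(Z''-\alpha^2Z)(\bar\Psi''-\alpha^2\bar\Psi)\Big]dy .
\]
We consider it on $H_0^2(0,\infty)$ with the norm $\|Z\|_\nu^2=\|Z\|_{H^1}^2+\nu\|Z\|_{H^2}^2$. For $\nu=0$, its kernel in $H^1_0$ is given by \eqref{Rayleigh} with $\mu=i\alpha\mathsf c$.

Let $\Gamma\subset\{\operatorname{Re}\mu>0\}$ be a small circle around the eigenvalue from Lemma~\ref{Ray}. Let $\alpha$ range in a small interval $I$ around the corresponding wave number.

\emph{The form is invertible on $I\times\Gamma$, uniformly in small $\nu$ and in $\theta_0$.} Indeed, it is coercive except for the compact term containing $U'$. So a normalized sequence of approximate null vectors, with $\nu\to0$, satisfies $\|U'Z\|\ge c$. Its weak limit in $H^1_0$ is a nonzero solution of \eqref{Rayleigh}, which is impossible on $\Gamma$.

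Conjugation by $e^{\gamma y}$ changes the form by $O(\gamma)$. Hence the inverse is also bounded with a small exponential weight, and so are its derivatives in $(\alpha,\mu)$.

Consider the class of functions
\begin{equation}\label{class}
\zeta=\int_I\oint_\Gamma e^{i\alpha X-\mu s}Z(\alpha,\mu;y)\,d\mu\,d\alpha .
\end{equation}
The amplitude $Z$ is smooth in $(\alpha,\mu)$, compactly supported in $\alpha$, and takes values in the weighted space. These functions decay exponentially in $s\ge0$ and in $y$, and faster than any power in $X$. Differentiation in $X$ or $s$ preserves the class. So does multiplication by $X$ or $s$, by integration by parts in $\alpha$ or $\mu$.

Let $Z_0$ be the inverse of the form applied to a functional independent of $\mu$, times a bump in $\alpha$. By Cauchy's theorem, $\mathfrak a_0(\zeta_0,\cdot)=0$. Take for the functional the $H^1$-pairing with the eigenfunction of Lemma~\ref{Ray}. As $\nu\to0$, the function $\zeta_0|_{s=0}$ converges weakly to its inviscid counterpart. The latter is nonzero, because $\Gamma$ encloses the eigenvalue.

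We now treat $\mathfrak a_1$, with its coefficients cut off at $y=1/\rho$. They depend on $X$ and $s$ only through $\phi-\theta_0=\ell_fX-O(\eb)s$. Replace them by their Taylor polynomials of high order in this variable.

By Proposition~\ref{wave}(c), the resulting terms are of two kinds. The inviscid ones have coefficients $O(\eb^{3/4})$, with at most two $y$-derivatives on $\zeta$ and one on $\psi$. The viscous ones have coefficients $O(\nu\eb)$. So on amplitudes $\mathfrak a_1$ is $O(\eb^{3/4}\nu^{-1/2})=O(\eb^{1/4})$ in the norm $\|\cdot\|_\nu$, with a loss of finitely many derivatives in $(\alpha,\mu)$.

Solve $\mathfrak a_0(\zeta_{j+1},\cdot)=-\mathfrak a_1(\zeta_j,\cdot)$ on amplitudes. Then $\zeta_j=O(\eb^{j/4})$ in the class \eqref{class}. Sum sufficiently many terms, take the real part, and cut off at $|X|,y\le1/(4\rho)$. This gives \eqref{adj}. The weak convergence of $\zeta_0$ gives writability. The exponential decay in $s$ gives the bound at $t=\tau$.
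\end{proof}

\subsection{Writing into packets}
Call a solution $v$ of \eqref{lin} \emph{regular} at a given time if $\|v\|_{H^2}\le\lambda^3\|v\|$. Let $O$ be $\D$ with at most two closed disks removed. Call $v$ \emph{readable in $O$} if $\|Dv\|_{L^2(O)}\ge\lambda^{-1}\|v\|$.

Let $\sigma$ and $\kappa_1$ be small absolute powers of $1/\lambda$, chosen in this order in the next proof. Put $\kappa_{i+1}=\kappa_i^4$ for $i=1,\dots,4$.

A \emph{window} is a time interval of length $2\lambda\sigma$. During a window we apply successive controls with $\|w\|_{C^3_{t,x}}\le\lambda^{-2}$. Regularity, readability and the norm $\|v\|$ always refer to the start of the window.

We use the embedding $H\cap H^1\subset\mathcal D(A^{1/8})$, where $\mathcal D$ denotes the domain. With Duhamel's formula, it shows that $\|v(t)\|_{H^2}\le C\|v\|_{H^2}$ during a window. It also gives
\begin{equation}\label{short}
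\|v(t)-v\|_{H^1}\le\lambda^pt^{1/2}\|v\|_{H^2},\qquad\|v(t)-v\|\le\lambda^pt^{1/8}\|v\|_{H^1}.
\end{equation}
The second estimate holds for all $v\in H\cap H^1$.

\begin{lemma}\label{write}
Consider one of the four families, and suppose that less than a sufficiently small fixed fraction of it has been used. Let $O$ be at distance at least $r_1/30$ from the family if it is slow, and at least $1/3$ if it is fast. Let $v$ be regular and readable in $O$, and let $\kappa\in\{\kappa_1,\dots,\kappa_5\}$.

Then, at any time in the window, there are an unused packet $z$ and a control $w$ of duration $2\sigma$ after which
\[
|(z,v)|\ge\kappa^3\|v\| .
\]
The control is supported in the union of $O$ and the cell of $z$, and $\int\|w\|_{C^3_x}dt\le\lambda^p\kappa$.
\end{lemma}

\begin{proof}
Let $\|v\|=1$, and cover $O$ by squares of side $\lambda^{-p}$. Since $\|v\|_{H^2}\le\lambda^p\|Dv\|_{L^2(O)}$, there is a square inside $O$ on which the mean oscillation of $Dv$ is small compared with its mean, and the mean is at least $c\lambda^{-1}$. Let $b$ be its center. We obtain a bump $\varphi$ in this square such that
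\[
\|\varphi\|_{C^4}\le\lambda^p,\qquad\int|\varphi||Dv|\le C,\qquad|\beta|=1,\quad\text{where }\beta=\int\varphi\,Dv .
\]
Put $w_2=\rot\varphi$ and $g=B_{w_2}v$. By Lemma~\ref{far}, near the family we have
\[
g=2\rot_x\big(\beta:\nabla_b^2\cG(x,b)\big)+o(1),\qquad|\nabla g|\le C\rho^{-p}.
\]

For a slow family, \eqref{Glow} gives $|g(a)|\ge c$ at the center $a$ of every cell. For a fast family, note that $\beta:\nabla_b^2\cG(\cdot,b)$ is a nonzero harmonic function vanishing on the arc. Its gradient cannot vanish on the whole arc. By compactness in $(b,\beta)$, we have $|g(a)|\ge c$ for a fixed fraction of the cells.

In either case choose an unused packet with $|g(a)|\ge c$. Take the field $w_1$ associated with $e=g(a)/|g(a)|$. Then
\begin{equation}\label{couple}
(z,B_{w_1}g)=|g(a)|\,(z,\partial_ew_1)+O(\ell\rho^{-p})\ge c .
\end{equation}

Let $\vartheta\ge0$ be a bump on $(0,\sigma)$ with integral $1$. Consider the four controls
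\[
w=k_2\vartheta(t)w_2+k_1\vartheta(t-\sigma)w_1,\qquad k_1,k_2\in\{0,\kappa\}.
\]
By \eqref{short}, switching on $k_2$ changes $v(t)$, for $\sigma\le t\le2\sigma$, by $-\kappa(g+O(\lambda^p\sigma^{1/8}))$ in $L^2$.

The field $w_2$ vanishes on the cell. So by (P2), the mixed difference in $(k_1,k_2)$ of the final value of $(z,v)$ equals
\[
\kappa^2\big[(z,B_{w_1}g)+O(\lambda^p\sigma^{1/8})\big]+O(\lambda^{p-N}).
\]
For small $\sigma$ this is at least $c\kappa^2$, by \eqref{couple}. Hence one of the four controls gives $|(z,v)|\ge c\kappa^2\ge2\kappa^3$.

Finally, $\|w\|_{C^3_{t,x}}\le\lambda^p\sigma^{-4}\kappa\le\lambda^{-2}$ if $\kappa_1$ is small enough.
\end{proof}

Let $F$ be a finite-dimensional space of regular solutions. Put $\cN(v)=\|v\|^2$, and let $\cQ$ be a positive definite quadratic form on $F$.

\emph{Filling at level $\kappa$} is the following procedure. As long as some readable $v\in F$ has $\cQ(v)<\kappa^6\cN(v)$, apply Lemma~\ref{write} to it and add $(z,\cdot)^2$ to $\cQ$. Each such operation at least doubles $\det\cQ$.

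The cells are disjoint, so the added terms sum to at most $C\cN$. By (P2), an operation affects an earlier value $(z,v)$ only negligibly, unless $O$ meets the cell of $z$.

\begin{lemma}\label{fill}
Let $F$ be a space of regular solutions with $\dim F=d$ and $\|Dv\|_{L^2(O)}\ge2\lambda^{-1}\|v\|$ on $F$. Take the two fast families, with $d\le\rho^2\lambda^{1/2}$, or the two slow families, with $d\le\rho^{15}\lambda^{7/8}$. Let $i\le4$. There are controls of levels $\kappa_i$ and $\kappa_{i+1}$, supported in $O$ and in at most $Cd\log\lambda$ cells, after which
\[
\sum_z(z,v)^2\ge c\,\kappa_{i+1}^6\|v\|^2\qquad\text{for all }v\in F .
\]
\end{lemma}

\begin{proof}
Surround the two families by disjoint disks $O_1$ and $O_2$. Their radius is $r_1/10$ in the slow case and $1/2$ in the fast case. Every $v\in F$ is readable in $O\setminus\overline{O_1}$ or in $O\setminus\overline{O_2}$.

Fill the first family at level $\kappa_i$, reading in $O\setminus\overline{O_1}$ and starting from $\cQ=\frac12\kappa_i^6\cN$. Since $\cQ\le C\cN$ throughout, this stops after at most $Cd\log\lambda$ operations. Then fill the second family in the same way at level $\kappa_{i+1}$, reading in $O\setminus\overline{O_2}$.

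The second stage changes the values stored in the first family by at most $\lambda^p\kappa_{i+1}\|v\|$. This is much less than $\kappa_i^3\|v\|$ when $\kappa_1$ is a sufficiently high power of $1/\lambda$.
\end{proof}

\subsection{Growth of volumes}
Put $n=\lfloor\rho^{15}\lambda^{7/8}\rfloor$ and $l=\lfloor\rho^2\lambda^{1/2}\rfloor$.

\begin{proposition}\label{epoch}
Let $F$ be an $n$-dimensional space of regular initial data. There is a control, of duration between $\tau$ and $\ell_s^2$ and with $\|w\|_{C^3_{t,x}}\le\lambda^{-2}$, such that the propagator along $u+w$ maps $F$ to a space of regular fields and at least doubles its volume.
\end{proposition}

\begin{proof}
Let $t_j=j\tau$ and $\cN_j(v)=\|v(t_j)\|^2$. We act only in windows starting at the times $t_j$. The slow families are fixed once, and new fast families are taken at each $t_j$. Fix an $l$-dimensional subspace $F_0\subset F$. Let $O_*=\{r_1/2<|x|<1\}$; this set does not meet the slow cells.

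\emph{The first window.} Apply Lemma~\ref{fill} with $O=\D$ to $F_0$ and the fast families, at levels $\kappa_1,\kappa_2$. Then apply it to $F$ and the slow families, at levels $\kappa_3,\kappa_4$. Let $\cQ_0=\sum(z,\cdot)^2$, summed over the slow packets used and evaluated at the end of the window. Then $\cQ_0\ge c\kappa_4^6\cN_0$.

\emph{The window at $t_j$, $j\ge1$.} Apply Lemma~\ref{fill} with $O=O_*$ to $F_0$ and the fast families, at levels $\kappa_1,\kappa_2$. Then fill a slow family at level $\kappa_5$, reading in $O_*$ and starting from $\cQ_{j-1}$. Call the resulting form $\cQ_j$.

In both cases the slow operations have lower levels, so they do not spoil the bound for the fast packets.

We show by induction that the construction is possible and that
\begin{equation}\label{inv}
\kappa_5^6\,\cN_j\le\cQ_j\le C\cN_j .
\end{equation}
This holds for $j=0$. Assume it up to index $j$. In particular, $\|v(t_i)\|\le\kappa_5^{-3}\cQ_j(v)^{1/2}$ for all $i\le j$.

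\emph{(i) Stored values persist.} By Proposition~\ref{wave}(a), norms grow by at most $\lambda^{CK}$ in one step. Later controls vanish on the slow cells already used. So if $N$ is large, (P2) shows that the stored values change only by $o(\cQ_j(v)^{1/2})$ in total. Hence
\begin{equation}\label{persist}
\cQ_j\le C\cN_{j+1}.
\end{equation}

\emph{(ii) Regularity.} In the rotating frame, the uncontrolled equation is autonomous. Its generator has domain $\mathcal D(A)$ and, after a shift by $C\lambda^2$, is uniformly sectorial. Smoothing and the moment inequality give, for every integer $q\geq2$,
\[
\|v(t)\|_{H^2}\le C_q\lambda^2\|v(t)\|^{1-1/q}\|v(t-\lambda^{-2})\|^{1/q},\qquad t=t_{j+1}.
\]
By \eqref{inv} and \eqref{persist}, the ratio of the last two norms is at most a fixed power of $\lambda$. Taking $q$ large, we see that all $v\in F$ are regular at $t_{j+1}$.

\emph{(iii) Readability.} We claim that
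\begin{equation}\label{readable}
\cQ_j(v)\le\kappa_5^6\,\cN_{j+1}(v)\quad\Longrightarrow\quad\|Dv(t_{j+1})\|_{L^2(O_*)}\ge2\lambda^{-1}\|v(t_{j+1})\| .
\end{equation}
In $|x|<r_1$, the vorticity $\omega=\curl v$ solves
\[
\partial_t\omega+u\cdot\nabla\omega-\Delta\omega=-\curl(w\cdot\nabla v+v\cdot\nabla w).
\]
Use the energy estimate with the radial weight $\exp(-(|x|-r_1/2)_+/\ell_s)$, cut off near $|x|=r_1$. The transport term drops out, the elapsed time is at most $\ell_s^2$, and the cut-off error is $O(\lambda^{-\infty})$. Thus
\[
\|\omega(t_{j+1})\|_{L^2(|x|<r_1/2)}\le\lambda^p\Big(\|v(0)\|+\kappa_1\max_{i\le j}\|v(t_i)\|\Big).
\]
Under the hypothesis of \eqref{readable}, we have $\|v(t_i)\|\le\|v(t_{j+1})\|$ for $i\le j$. We also have $\|v(0)\|\le C(\kappa_5/\kappa_4)^3\|v(t_{j+1})\|$. So the right side is $o(\|v(t_{j+1})\|)$.

Since $\|\omega\|=\|\nabla v\|\ge c\|v\|$, most of the vorticity lies in $O_*$. Korn's inequality in this annulus, for fields vanishing on $\partial\D$, proves \eqref{readable}.

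\emph{(iv) Amplification.} For $v\in F_0$, Lemmas~\ref{packets}(b) and~\ref{fill} together with (P2) give
\[
\|v(t_{j+1})\|\ge c\lambda^K\kappa_2^3\|v(t_j)\| .
\]
Fix $K$ so that $\lambda^K\kappa_2^3\kappa_5^3\ge\lambda$. Then \eqref{inv} yields
\begin{equation}\label{gain}
\kappa_5^6\,\cN_{j+1}\ge2\cQ_j\qquad\text{on }F_0 .
\end{equation}

By \eqref{readable} and \eqref{gain}, the space $F_0$ satisfies the hypothesis of Lemma~\ref{fill} at $t_{j+1}$. By \eqref{readable}, every vector that violates the lower bound in \eqref{inv} is readable in $O_*$. So filling restores this bound. The upper bound follows from \eqref{persist}. This completes the induction, provided that enough slow packets and enough time are available.

\emph{(v) Counting.} We have $\cQ_{j+1}\ge\cQ_j$ on $F$, and $\cQ_{j+1}\ge2\cQ_j$ on $F_0$. Hence
\[
\det\cQ_{j+1}\ge2^l\det\cQ_j .
\]
Stop at the first $j$ for which $\det\cQ_j\ge\kappa_4^{-7n}\det\cQ_0$.

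One window increases the determinant by at most $\lambda^{Cn}$, and each slow packet used after the first window at least doubles it. So at most $Cn\log\lambda=o(\rho^{14}\lambda^{7/8})$ slow packets are used. The total time is at most
\[
C\,\frac{n\log\lambda}{l}\,\tau\le C\rho^{13}\lambda^{-7/8}\log^2\lambda<\ell_s^2 .
\]
Finally, by \eqref{persist},
\[
\det\cN_{j+1}\ge c^n\det\cQ_j\ge c^n\kappa_4^{-n}\det\cN_0\ge4\det\cN_0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Work in the rotating frame. Let $\mathcal M$ be the set of $n$th exterior powers of the propagators along $u+w$. Here $w$ ranges over all controls with the duration and the $C^3$-bound stated in Proposition~\ref{epoch}. The set $\mathcal M$ is precompact and consists of compact operators.

Start from the span of the first $n$ Stokes eigenfunctions, which is regular, and apply Proposition~\ref{epoch} repeatedly. For every $j$ we obtain a product of $j$ elements of $\mathcal M$ with norm at least $2^j$.

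We now use the Berger--Wang formula of Shulman and Turovskii \cite{ST}. It states that for a precompact set of compact operators on a Banach space,
\[
\lim_{j\to\infty}\sup_{M\in\mathcal M^j}\|M\|^{1/j}=\limsup_{j\to\infty}\sup_{M\in\mathcal M^j}r(M)^{1/j},
\]
where $r$ is the spectral radius. So some finite product has spectral radius greater than $1$.

Repeat the corresponding sequence of controls periodically. The spectral radius of compact operators is continuous. We may therefore lengthen the period slightly, so that the frame turns through a rational multiple of $2\pi$ in one period. Then $u+w$ is periodic in the original frame and satisfies the hypothesis of Theorem~\ref{share}.

By Proposition~\ref{wave}(a), the controls change the force by $O(1)$. Theorem~\ref{share} gives a smooth periodic force with Grashof number at most $C\rho^{-p}\lambda$ and
\[
\dim_H\mathcal A\ge\lfloor\rho^{15}\lambda^{7/8}\rfloor .
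\]
Here $\rho=\lambda^{-1/(4m+12)}$, the exponent $p$ is absolute, and $\lambda$ is any sufficiently large number. Taking $m$ large in terms of $\eta$ proves the theorem. \qed

\end{document}
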